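\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}

\title{Decremental Minimum-Cost Flow in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bernstein, Probst and Wulff-Nilsen [STOC 19] showed that the strongly-connected components (SCCs) of a directed graph can be maintained under edge deletions in polylogarithmic amortized time. For directed flow problems, the best known amortized time is $m^{o(1)}$, due to van den Brand et al.\ [FOCS 24].

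We show that polylogarithmic time suffices for minimum-cost flow. For a directed graph with $m$ edges and integer data bounded by $U$, our randomized algorithm decides exactly, after every deletion, whether the demands can still be routed within a given budget. It also maintains the set of edges that some feasible flow uses. The total time is $m\log^{O(1)}(mU)$. Decremental SCC is the case in which all demands are zero.

The result gives $(1+\epsilon)$-approximate decremental maximum flow and minimum-cost flow values in total time $\epsilon^{-1}m\log^{O(1)}(mU)$. The data structure uses only two black boxes, undirected expander decomposition and expander pruning.
\end{abstract}

\section{Introduction}

A flow instance is a directed graph with $m$ edges, together with integer capacities, costs $c_e$ and vertex demands $d_v$, all of absolute value at most $U$. A flow $f\ge0$ is \emph{feasible} if it respects the capacities and has net inflow $d_v$ at every vertex $v$. Its cost is $c^\top f$. An edge is \emph{usable} if some feasible flow is positive on it. We write $\Ot(\cdot)$ to hide factors $\log^{O(1)}(mU)$.

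We study \emph{decremental} instances, whose edges are deleted one at a time. Under the OMv conjecture, even $s$-$t$ reachability needs polynomial time per operation if insertions are also allowed, or if the bound is to be worst-case \cite{HKNS15}. The goal is therefore total update time $\Ot(m)$.

With zero demands and positive capacities, the usable edges are those inside SCCs. For this case the $O(mn)$ bounds of \cite{ES81,RZ08} on $n$-vertex graphs were improved in \cite{HKN14,CHILP16}. Bernstein, Probst and Wulff-Nilsen \cite{BPW19} then reached $O(m\log^4 n)$ expected time, and asked whether such a bound extends to distances and whether randomness is needed.

Later progress on both questions came from flow algorithms. Chen et al.\ \cite{CKLPPS22} solved static minimum-cost flow in time $m^{1+o(1)}$, and the same bound was obtained under insertions \cite{CKLMP24} and under deletions \cite{BCK24}. The decremental algorithm, by van den Brand et al., takes time $m\cdot e^{O(\log^{3/4}m\log\log m)}$ for polynomially bounded $U$. A deterministic variant maintains SCCs in time $m^{1+o(1)}$, and Cui et al.\ \cite{CLMW26} extended it to approximate single-source distances. A recent preprint \cite{NL26} announces near-linear time for the static flow problem. We know of no near-linear bound for decremental directed flow, even without costs. We prove one here.

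\begin{theorem}\label{thm:main}
Given a flow instance and an integer $F$, there is a randomized data structure with the operations:
\begin{itemize}
\item $\textsc{Delete}(e)$: removes the edge $e$;
\item $\textsc{Feasible}()$: reports whether some feasible flow has cost at most $F$;
\item $\textsc{Usable}(e)$: as long as such a flow exists, reports whether $e$ is usable.
\end{itemize}
Initialization and all deletions take total time $\Ot(m)$, and queries take constant time. For any fixed $\gamma$, all answers are correct with probability at least $1-(mU)^{-\gamma}$. Capacity decreases and cost increases are supported in amortized time $\Ot(1)$ each.
\end{theorem}

The adversary may choose its updates after seeing the answers, but does not see the random bits. This is the model of \cite{BPW19}. The exponent of the logarithm exceeds $200$, and we have not tried to lower it.

\begin{corollary}\label{cor:apps}
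Under edge deletions, the following can be maintained with high probability.
\begin{enumerate}
\item In total time $\Ot(m/\epsilon)$, for $0<\epsilon\le1$: a $(1+\epsilon)$-approximation of the maximum $s$-$t$ flow value, or of the minimum cost of a feasible flow when costs are nonnegative.
\item In total time $\Ot(m)$: whether a bipartite graph has a perfect matching, and which edges lie in one.
\item In total time $\Ot(m)$: the SCCs of a directed graph.
\end{enumerate}
\end{corollary}

The last item recovers the theorem of \cite{BPW19} with more logarithms. Our algorithm also computes a static minimum-cost flow in time $\Ot(m)$ (Appendix~\ref{app:flow}). We claim no priority for that bound, and we use nothing from \cite{NL26}.

Several ingredients come from earlier work. Moving a dual solution along cuts, and recognizing useless edges by their large slack, follows \cite{BCK24}. Expander hierarchies are due to Goranci et al.\ \cite{GRST21}, and a hierarchy in which edges only move up is central to \cite{BPW19}. Doubling the edges of sparse cuts is the congestion balancing of \cite{BPS20}. Ball growing on contracted graphs and random radii go back to \cite{AKPW95,Bar96}. M\k{a}dry \cite{Mad13} changed barrier weights and costs during an interior point method, and Liu \cite{Liu25} used a steep barrier to make unwanted events expensive. Our contribution is a barrier under which slacks essentially only grow, together with a way to pay for the precision that an expander hierarchy loses on each level.

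\section{Preliminaries}

\paragraph{Removing capacities.}
Replace each edge $e=(u,v)$ of capacity $k$ by a new vertex $v_e$ of demand $k$, an edge $(u,v_e)$ of cost $c_e$, and an edge $(v,v_e)$ of cost $0$. Decrease $d_v$ by $k$. Flow $f_e$ on $e$ corresponds to flows $f_e$ and $k-f_e$ on the new edges, and deleting $e$ corresponds to deleting $(u,v_e)$.

From now on $G=(V,E)$ is this uncapacitated instance and $m=|E|\ge2$. It has no loops, and we may assume that it starts without isolated vertices. Its feasible flows form an integral polytope contained in $[0,U]^E$. We may therefore assume $|F|\le mU^2+1$.

\paragraph{Parameters.}
Let $q$ be a power of two between $C\lg(mU)$ and $2C\lg(mU)$, for a sufficiently large constant $C$. Constants hidden in $O(\cdot)$ do not depend on $C$. Put
\[
\tau=q^{34},\quad \rho=q^{37},\quad H=q^{43},\quad \alpha=q^{-50},\quad K=q^{51},\quad M=2^{q/16}.
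\]
Note that $\tau^3=K^2$, and that $M$ exceeds any fixed polynomial in $m,U,q$ once $C$ is large. Let $R_i=K^i/M$, and let $L$ be the least integer with $R_{L-1}\ge M$. Then $R_L<K^2M$ and $L\le\lg(R_L/R_0)\le q/6$.

\paragraph{Expanders.}
Let $\Gamma$ be an undirected multigraph in which a loop adds one to the degree. It is an \emph{$\alpha$-expander} if every vertex set $A$ with at most half of the total degree has at least $\alpha\deg(A)$ edges to its complement. The graph $\Gamma\{A\}$ is the subgraph induced by $A$, with each edge leaving $A$ turned into a loop.

\begin{lemma}[{Saranurak and Wang \cite[Theorems 1.2 and 1.3]{SW19}}]\label{lem:sw}
Let $\Gamma$ have $N$ edges.
\begin{enumerate}
\item A randomized algorithm running in time $O(\alpha^{-1}N\log^4N)$ finds, with high probability, a partition of the vertices such that $\Gamma\{A\}$ is an $\alpha$-expander for each part $A$, and $O(\alpha N\log^3N)$ edges join different parts.
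\item Suppose that $\Gamma$ is an $\alpha$-expander and undergoes at most $\alpha N/10$ edge deletions. A deterministic algorithm maintains a growing set $P$ of \emph{pruned} vertices such that, after $k$ deletions, $\deg(P)\le8k/\alpha$ and $\Gamma\{V(\Gamma)\setminus P\}$ is an $\alpha/6$-expander. It takes total time $O(\alpha^{-2}k\log N)$.
\end{enumerate}
\end{lemma}

\section{Overview}\label{sec:overview}

This section defines the state of the algorithm and explains the choice of parameters.

\paragraph{Slacks and tolls.}
We maintain vertex potentials $y_v$, a multiplier $t>0$, and a \emph{toll} $a_e\ge0$ on each edge. The \emph{slack} of $e=(u,v)$ and the \emph{dual value} are
\[
s_e=a_e+tc_e+y_u-y_v,\qquad D=d^\top y-t(F+\tfrac12).
\]
Every flow $f$ that meets the demands satisfies
\begin{equation}\label{eq:dual}
D+(s-a)^\top f=t\,(c^\top f-F-\tfrac12).
\end{equation}
Slacks stay positive. Hence $D$ is bounded above as long as some flow of cost at most $F$ pays little toll.

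\paragraph{Nominal flows.}
Each edge has an integer \emph{weight} $w_e$ and a \emph{length} $\ell_e$ close to its slack. With $x_e=s_e/\ell_e$ and $(z)_+=\max\{z,0\}$, its \emph{nominal flow} is
\[
h_e=\frac{w_e}{\ell_e}\bigl(1+q^4(1-x_e)_+\bigr).
\]
This flow rises steeply as soon as the slack drops below the length. The algorithm moves $y$ and $t$ until $h$ can be corrected to a feasible flow of cost less than $F+\frac12$.

Each edge also has a \emph{level}, and we write $R_e=R_i$ if its level is $i$. There are three operations on an edge.
\begin{itemize}
\item $\textsc{Double}(e)$ sets $\ell_e\gets\min\{\ell_e,s_e\}$ and $w_e\gets2w_e$.
\item $\textsc{Stretch}(e)$ sets $\ell_e\gets2\ell_e$, and then raises the level by one if $\ell_e>R_e$.
\item $\textsc{Lift}(e)$ adds $(\tau-1)s_e$ to $a_e$, multiplies $\ell_e$ and $w_e$ by $\tau$, and raises the level by one.
\end{itemize}
An edge that reaches level $L$ is \emph{retired}. An edge that is neither deleted nor retired is \emph{active}. Initially $y=0$ and $t=M^{-2}$, and each edge has level $0$, weight $1$, length $R_0$ and toll $R_0-tc_e$, so that $x_e=1$.

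Inactive edges keep their last weight. Let $W$ be the total weight of all edges, active or not. Let $\vol(v)$ be the total weight of all edges at $v$, and $\vol(A)=\sum_{v\in A}\vol(v)$. We will show that $W\le2m$. An edge is thus doubled only $O(\log m)$ times, and its length will never fall below half of an earlier value. For this reason no edge ever has to move down a level.

\paragraph{The hierarchy.}
We maintain partitions $\cP_0,\dots,\cP_L$ of $V$, each refining the next. Their sets are called \emph{nodes}. The partition $\cP_0$ consists of singletons. The others start as $\{V\}$ and are only ever refined. Both ends of an active level-$i$ edge always lie in the same node of $\cP_{i+1}$.

The \emph{children} of $X\in\cP_{i+1}$ are the nodes of $\cP_i$ inside it. We identify a set $A$ of children with its union, and write $\partial A$ for the active level-$i$ edges with exactly one end in $A$. Before answering queries, we ensure for every $X$ and $A$ that
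\begin{equation}\label{eq:exp}
\vol(A)\le\tfrac12\vol(X)\quad\Longrightarrow\quad w(\partial A)\ge\tfrac{\alpha}{72}\vol(A).
\end{equation}
Suppose that $h$ meets the total demand of every node $Y\in\cP_i$ up to an error of about $\vol(Y)/(KR_i)$. Then \eqref{eq:exp} lets us remove all errors from the top down. When a node has a larger error, we shift its potentials.

\paragraph{Why the losses do not multiply.}
The required precision grows by a factor $K$ per level. Losses of this kind produce the $m^{o(1)}$ factor in \cite{BCK24}. Up to polylogarithmic factors, we must recompute $h_e$ whenever $s_e$ has moved by $\ell_e^2/R_e$, and such a movement raises a potential function by $w_e\ell_e^2/R_e^2$. We maintain $w_e\ell_e^2\ge(R_e/K)^2$, so each recomputation is paid for, whatever its level.

To move an edge up, we must then multiply $w_e\ell_e^2$ by $K^2$. \textsc{Lift} does so by multiplying both $w_e$ and $\ell_e$ by only $\tau=K^{2/3}$. This leaves room for a radius $\rho$ with $\tau\ll\rho\ll1/\alpha$. A random ball of radius about $\rho$ cuts an edge with probability about $1/\rho$, so lifting the cut edges adds little weight and little toll. A set of radius about $\rho$ can be made an $\alpha$-expander by adding about an $\alpha\rho$ fraction to its weight. Both costs are small enough to sum over all levels.

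\section{Maintaining the hierarchy}\label{sec:hier}

Edge directions play no role in this section.

\begin{lemma}\label{lem:hier}
Suppose that edges are doubled, stretched and deleted in any order. There is a procedure \textsc{Repair} with the following properties, valid as long as $W\le M$.
\begin{enumerate}
\item When it returns, \eqref{eq:exp} holds.
\item It changes edges only by \textsc{Double} and \textsc{Lift}. All its calls together have added weight $O(W/q)$.
\item It lifts edges in rounds. In a round it doubles a set of edges, the \emph{zone}, and lifts only zone edges. Given the past and the zone, each is lifted with probability at most $2/\rho$.
\item It creates nodes only by carving a set out of an existing node. The carved sets have total volume $O(q^2W)$, and the total time is $Wq^{O(1)}$.
\end{enumerate}
\end{lemma}

We first assume that the algorithm of Lemma~\ref{lem:sw}(1) never fails, and return to this point at the end of the section. Each node stores its vertices and each vertex stores its nodes, so a set of children and its edges can be scanned in time $q^{O(1)}$ per unit of volume. Fix a level $i<L$ and a node $X\in\cP_{i+1}$.

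\paragraph{Boosting and carving.}
A nonempty set $S$ of children is \emph{sparse} if $\vol(S)\le\frac12\vol(X)$ and $w(\partial S)\le\alpha q^4\vol(S)$. To \emph{boost} a sparse set $S$, we double every edge of $\partial S$.

The \emph{counter} of a vertex of $X$ is the number of boosts in $X$ whose set contained it. Since children only split, all vertices of a child have the same counter. If a child $Y$ has counter $H$, then before any further boost in $X$ we \emph{carve} as follows.
\begin{enumerate}
\item Let $B_j$ be the set of children within $j$ hops of $Y$ along active level-$i$ edges. Find the least multiple $p\ge0$ of $\rho$ with $\vol(B_{p+\rho})\le(1+q^{-3})\vol(B_p)$.
\item The zone is the union of the disjoint sets $\partial B_j$ for $p\le j<p+\rho$. Choose $j$ uniformly among the $\rho/2$ indices in this range with the smallest $w(\partial B_j)$.
\item Make $B_j$ a new node of $\cP_{i+1}$, with counters zero. The rest of $X$ keeps its identity, and is discarded if empty.
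\item Double all zone edges, and then lift the edges of $\partial B_j$.
\end{enumerate}
The ends of a lifted edge lie in one node of $\cP_{i+2}$ unless the edge is retired, so the condition on levels is preserved. Since $(1+q^{-3})^{q^3}\ge2$, we have $p+\rho\le\rho q^4$. The search takes time $q^{O(1)}\vol(B_p)$.

Every zone edge has an end in $B_{p+\rho}\setminus B_p$. So the zone weighs at most $q^{-3}\vol(B_p)$, and $\partial B_j$ has at most a $2/\rho$ fraction of the zone's weight. As $4\tau\le\rho$, the carve adds weight at most $2q^{-3}\vol(B_j)$.

Let $N_X$ be the volume of $X$ at its creation plus all later increases of $\vol(X)$. Carving a set out of $X$ does not reduce $N_X$.

\begin{claim}\label{clm:volume}
Summed over all nodes $X$ that were ever in $\cP_{i+1}$, the carved sets have volume $O(qW)$, the numbers $N_X$ add up to $O(qW)$, and the boosted sets have volume $O(HqW)$.
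\end{claim}
\begin{proof}
Consider $\sum_{X\in\cP_{i+1}}\vol(X)\ln N_X$. Each of the $2W$ units of volume raises this sum by at most $q$ when it appears. Carving $B$ out of $X$ lowers it by $\vol(B)\ln(N_X/\vol(B))\ge0$. Hence the carves with $\vol(B)\le0.8N_X$ have total volume $O(qW)$.

Now suppose that $\vol(B)>0.8N_X$. The center $Y$ was contained in $H$ boosted sets. If a boost in $X$ separated the ends of an edge that is now active on level $i$, then these ends were in different children. The edge was therefore already on level $i$ and was doubled. This happens at most $q$ times per edge. Thus each vertex of $B$ is missing from at most $\rho q^5\le H/10$ of the $H$ sets.

By averaging, one of these sets $S$ has $\vol(B\cap S)\ge0.9\vol(B)$ in current volumes. When $S$ was boosted, its volume was at most $N_X/2<0.625\vol(B)$. So the vertices of $B$ have gained volume at least $\vol(B)/4$ while in $X$. We charge the carve to that gain. These vertices now leave $X$, so no gain is charged twice, and such carves have total volume at most $8W$.

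Next, $\sum_XN_X$ is at most $2W$ plus the carved volume. Finally, each vertex lies in at most $H$ sets boosted in $X$, so those sets have total volume at most $HN_X$.
\end{proof}

\paragraph{Epochs and credits.}
It remains to find a sparse set whenever \eqref{eq:exp} may fail. We divide the life of $X$ into epochs.

To open an epoch, let $N=\vol(X)$. Form the multigraph on the children with $w_e$ copies of each active level-$i$ edge $e$ between different children. Add loops so that each child $Y$ has degree $\vol(Y)$, with each vertex $v\in Y$ owning $\vol(v)$ of the edge ends and loops. Apply Lemma~\ref{lem:sw}(1).

If every part has volume below $0.9N$, then some union $S$ of parts has $N/10\le\vol(S)\le N/2$. To find it, take a part of volume at least $N/10$ or its complement; if there is no such part, collect parts greedily. Since $w(\partial S)=O(\alpha q^3N)$, the set $S$ is sparse. We boost it, and no epoch is opened. Otherwise the epoch opens. The large part, with its outgoing edges turned into loops, is the \emph{witness}, and we run Lemma~\ref{lem:sw}(2) on it.

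There are three kinds of \emph{changes} to $X$, each with a size.
\begin{itemize}
\item A weight increase raises $\vol(X)$. The size is the added volume.
\item A level-$i$ edge in $X$ is deleted or leaves level $i$. The size is its weight, and we delete its copies from the witness.
\item A set is carved out of $X$ or out of a child. The size is its volume, and we delete every witness edge or loop with an end owned by one of its vertices.
\end{itemize}
The epoch ends at the first change that takes the total size above $\alpha N/100$, and that change is not passed to the witness.

The \emph{credit} $r(Y)$ of a child is its current degree in the witness if it is an unpruned witness vertex, and $0$ otherwise. In particular, a child created during the epoch has no credit. For a set $A$ of children, $r(A)$ is the sum of their credits.

\begin{claim}\label{clm:credit}
During an epoch, $r(Y)\le\vol(Y)$ for each child $Y$, and $r(X)\ge\frac34\vol(X)$. Each set $A$ of children satisfies $w(\partial A)\ge\frac\alpha6\min\{r(A),r(X\setminus A)\}$.
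\end{claim}
\begin{proof}
The surviving edge ends at $Y$ are owned by vertices still in $Y$, which gives the first bound. The witness starts with at least $0.45N$ edges and loses $k\le\alpha N/100$ of them, so Lemma~\ref{lem:sw}(2) applies. It gives $r(X)\ge0.9N-8k/\alpha-2k\ge0.8N$, while $\vol(X)\le1.01N$. Each surviving witness edge between two children is a unit of weight of an active level-$i$ edge between them. The last bound now follows from the expansion of the unpruned part.
\end{proof}

\paragraph{Labels.}
Sets with little credit need a separate test. Each child has a label $z_Y\in\{0,\alpha,2\alpha,\dots,K\}$. Labels are zero when an epoch opens, and a set carved out of a child inherits its label.

Let $\psi$ be the convex function with $\psi(0)=0$ and $\psi'(z)=\max\{-1,\min\{z,1\}\}$. An active level-$i$ edge $e$ between children $Y$ and $Y'$ sends $w_e\psi'(z_Y-z_{Y'})$ units from $Y$ to $Y'$. Let $\out(Y)$ be the net amount sent by $Y$. A \emph{label step} does one of the following:
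\begin{itemize}
\item it raises $z_Y$ by $\alpha$, if $z_Y<K$ and $\out(Y)<\alpha(\vol(Y)-6r(Y))$;
\item it lowers $z_Y$ by $\alpha$, if $z_Y>0$ and $\out(Y)>\alpha(3\vol(Y)-6r(Y))$.
\end{itemize}

\begin{claim}\label{clm:labels}
The label steps of an epoch take time $Nq^{O(1)}$. Suppose that no step applies. If all labels are below $K$, then $X$ satisfies \eqref{eq:exp}. Otherwise a sparse set $S$ can be found in time $\vol(S)q^{O(1)}$.
\end{claim}
\begin{proof}
Consider the function
\[
\sum_{e}w_e\psi(z_Y-z_{Y'})-\sum_Y\alpha\bigl(2\vol(Y)-6r(Y)\bigr)z_Y,
\]
where $e$ ranges over the active level-$i$ edges in $X$, and $Y,Y'$ contain its ends. It starts at zero and is always at least $-O(KN)$. Changes and losses of credit alter it by $O(KN)$ in total. An edge arriving on level $i$ has equal labels at its ends, so its arrival has no effect.

The derivative in $z_Y$ is $\out(Y)-\alpha(2\vol(Y)-6r(Y))$, and it is $\vol(Y)$-Lipschitz in $z_Y$. A step at $Y$ therefore lowers the function by at least $\alpha^2\vol(Y)/2$. The step takes time $\vol(Y)q^{O(1)}$, including the updates to $\out(\cdot)$. This proves the time bound.

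Suppose that no step applies and all labels are below $K$. Let $\vol(A)\le\frac12\vol(X)$. Summing over $A$ gives $w(\partial A)\ge\alpha(\vol(A)-6r(A))$, which proves \eqref{eq:exp} if $r(A)\le\vol(A)/12$. Otherwise \eqref{eq:exp} follows from Claim~\ref{clm:credit}, because
\[
r(X\setminus A)\ge\vol(X\setminus A)-\tfrac14\vol(X)\ge\tfrac12\vol(A).
\]

Suppose instead that some label is $K$. Let $S_j$ consist of the children with label at least $K-j$. Since $(1+\alpha)^K\ge2^q>2W$, some integer $0\le j<K$ has $\vol(S_{j+1})\le(1+\alpha)\vol(S_j)$. Every edge of $\partial S_j$ sends a nonnegative amount out of $S_j$, and those that also leave $S_{j+1}$ send their full weight. All labels in $S_j$ are positive, so
\[
0\le\sum_{Y\subseteq S_j}\out(Y)\le\alpha\bigl(3\vol(S_j)-6r(S_j)\bigr).
\]
It follows that $w(\partial S_j)\le3\alpha\vol(S_j)+\vol(S_{j+1}\setminus S_j)\le4\alpha\vol(S_j)$. It also follows that $r(S_j)\le\frac12\vol(S_j)$, and hence $\vol(S_j)\le2(\vol(X)-r(X))\le\frac12\vol(X)$.

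We keep the children sorted by decreasing label, and scan them until the current prefix $S$ has $w(\partial S)\le4\alpha\vol(S)$. This happens at $S_j$ at the latest, so $S$ is sparse.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hier}]
As long as one of the following actions applies to some node, \textsc{Repair} performs the first that applies to that node: carve around a child with counter $H$; try to open an epoch if none is open; make a label step; boost the set of Claim~\ref{clm:labels} if some label is $K$. Item 1 follows from Claim~\ref{clm:labels}, and item 3 holds by construction.

By Claim~\ref{clm:volume}, the weight added on all levels is at most
\[
L\cdot\bigl(\alpha q^4\cdot O(HqW)+2q^{-3}\cdot O(qW)\bigr)=O(W/q).
\]
The same claim bounds the carved volume and the time for boosts and carves. An unsuccessful attempt to open an epoch is charged to its boost, which has volume at least $N/10$. An epoch takes time $Nq^{O(1)}$. If it ends, we charge it to its changes, whose sizes add up to $O(qW)$ per level. If it does not end, we charge it to $N_X$.
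\end{proof}

\paragraph{Failure probability.}
The guarantee of Lemma~\ref{lem:sw}(1) depends on the size of its input, which may be small. We use only that it succeeds with probability at least $1/2$, treating inputs of constant size by brute force. In each attempt we run it $q$ times, and discard executions that take too long or cut too many edges. If any remaining partition has no large part, we boost as above. Otherwise we keep all the witnesses for the epoch, each with its own credits and labels. We discard a witness if its pruning exceeds the time or degree bound of Lemma~\ref{lem:sw}(2).

Finding sparse sets used only the first two bounds of Claim~\ref{clm:credit}, and these hold for every witness that we keep. For \eqref{eq:exp}, one true expander among the witnesses suffices. An attempt thus goes wrong with probability at most $2^{-q}$. Below we analyze the idealized algorithm in which a correct partition is supplied whenever all $q$ executions fail. There will be $\Ot(m)$ attempts, so it coincides with the real algorithm except with probability at most $1/M$. We stop the real algorithm if it exceeds the time bound of the idealized one.

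\section{Handling deletions}\label{sec:delete}

A \emph{run} starts in the initial state of Section~\ref{sec:overview}, with all previously deleted edges inactive. It calls the procedure \textsc{Fix} below at the start and after every deletion.

For each active edge we store the slack $\tilde s_e$ and the nominal flow $\tilde h_e$ from its last refresh, with $\tilde h_e$ rounded up to a multiple of $M^{-2}$. We maintain $D$, the demand $d(Y)$ of each node $Y$, and the quantities
\[
b(Y)=d(Y)-\sum_{e\text{ enters }Y}\tilde h_e+\sum_{e\text{ leaves }Y}\tilde h_e,
\qquad
\Theta=D+m+\sum_e\tilde h_e(\tilde s_e-a_e).
\]
These sums range over active edges. An edge is \emph{dirty} at the start of the run. It becomes dirty again when it is doubled or lifted, when one of its ends lies in a carved set, or when one of its alarms rings.

\medskip\noindent
\textbf{Procedure} \textsc{Fix}. Repeatedly perform the first step that applies, and return when none does.
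\begin{enumerate}
\item \emph{Refresh} a dirty active edge $e$. If $x_e\le1-\frac1{4q}$, call $\textsc{Double}(e)$. If $x_e\ge2$, call $\textsc{Stretch}(e)$. If $e$ is still active, store $\tilde s_e$ and $\tilde h_e$, mark $e$ clean, and reset its alarms as follows. Let $\delta_e$ be the largest power of two that is at most $\ell_e^2/(q^6KR_e)$. Each node containing exactly one end of $e$ gets an alarm, which rings once that node has been shifted by a further total distance $\delta_e$.
\item Call \textsc{Repair}, if it has an action to perform.
\item \emph{Shift} a node $Y\in\cP_i$, $0\le i\le L$, that has $|b(Y)|>2\vol(Y)/(KR_i)$. That is, move all $y_v$ with $v\in Y$ together, up if $b(Y)>0$ and down otherwise, until an alarm of an active edge rings.
\item If $\Theta>m/2$, \emph{scale}: mark all edges dirty and multiply $y$ and $t$ by $1+1/K$.
\end{enumerate}
We regard shifts and scalings as continuous motions. The run \emph{aborts} at the moment $D$ reaches $m$ or $t$ reaches $M$. If no active edge enters or leaves a shifted node $Y$, then $b(Y)=d(Y)$, so $D$ increases and the run aborts.

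\begin{lemma}\label{lem:inv}
As long as $W\le M$, each edge satisfies the following while it is active and at the moment it is retired.
\begin{enumerate}
\item[(a)] $\ell_e\le R_e$ and $w_e\ell_e^2\ge(R_e/K)^2$.
\item[(b)] $1-\frac1{2q}\le x_e\le3$.
\item[(c)] $\ell_e$ is at least half of each of its earlier values.
\item[(d)] $|s_e-a_e|\le11\ell_e$.
\item[(e)] If $e$ is clean, then $|s_e-\tilde s_e|\le\ell_e/(q^5K)$, $|h_e-\tilde h_e|\le w_e/(KR_e)$ and $\tilde h_e\le q^4w_e/\ell_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction over time.

(a) By (b), \textsc{Double} multiplies $w_e\ell_e^2$ by at least $2(1-\frac1{2q})^2\ge1$. If \textsc{Stretch} raises the level from $i$, the new length lies in $(R_i,2R_i]$. \textsc{Lift} multiplies $\ell_e$ by $\tau\le K$ and $w_e\ell_e^2$ by $\tau^3=K^2$.

(c) Only \textsc{Double} shortens an edge. It is applied at most $q$ times, and $(1-\frac1{2q})^q\ge\frac12$.

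(d) The initial toll lies in $[0,2R_0]$, and $2R_0\le4\ell_e$ by (c). A lift adds at most three times the new length. By (c), these new lengths grow by a factor of at least $\tau/2$ from one lift to the next, and the last is at most $2\ell_e$. Lifts therefore add at most $7\ell_e$. So both $a_e$ and $s_e$ lie in $[0,11\ell_e]$.

(e) At most $q$ nodes contain exactly one end of $e$, and they stay the same while $e$ is clean. Hence $|s_e-\tilde s_e|\le q\delta_e\le\ell_e^2/(q^5KR_e)$. As a function of $s_e$, the flow $h_e$ is $(q^4w_e/\ell_e^2)$-Lipschitz. The rounding error is at most $M^{-2}\le1/(2KR_L)$. With (a) and (b), the three bounds follow.

(b) A refresh leaves $x_e$ in $(1-\frac1{4q},2)$. \textsc{Double} replaces $x_e$ by $\max\{x_e,1\}$, and \textsc{Lift} preserves it. Motions begin only when all active edges are clean. So before the next refresh, shifts change $x_e$ by at most $1/(q^5K)$, and at most one scaling occurs. It changes $s_e$ by $(s_e-a_e)/K$, and thus $x_e$ by at most $11/K$.
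\end{proof}

The next lemma holds for every outcome of the random choices in the carves, whether or not the instance is feasible.

\begin{lemma}\label{lem:energy}
Throughout a run, $W\le2m$ and $D\ge-2qm$. At most $O(q^7K^4m)$ alarms ring.
\end{lemma}
\begin{proof}
Assume for now that $W\le M$. Define
\[
P_e=w_e\Bigl(\tfrac12q^4(1-x_e)_+^2-x_e\Bigr),\qquad
\Psi=D+m\ln(tM^2)-\sum_{e\in E}P_e,
\]
where $P_e$ is frozen when $e$ becomes inactive. Then $\partial P_e/\partial s_e=-h_e$. Initially $\Psi=D+m\ge0$. Since $t\le M$ and $P_e\ge-3w_e$, we always have $\Psi\le D+qW/4$. We go through the ways in which $\Psi$ changes.

\emph{Shifts.} Raising a node $Y\in\cP_i$ changes $\Psi$ at the rate obtained from the formula for $b(Y)$ by replacing $\tilde h$ with $h$. The active edges entering or leaving $Y$ have level at least $i$ and total weight at most $\vol(Y)$. By Lemma~\ref{lem:inv}(e), the rate is within $\vol(Y)/(KR_i)$ of $b(Y)$. A shift therefore increases $\Psi$ at a rate of at least
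\[
\frac{\vol(Y)}{KR_i}\ \ge\sum_{e\text{ enters or leaves }Y}\frac{w_e}{KR_e}.
\]
Assign each term to the alarm of $e$ at $Y$. By Lemma~\ref{lem:inv}(a), an alarm that rings has received at least
\begin{equation}\label{eq:alarm}
\delta_e\cdot\frac{w_e}{KR_e}\ \ge\ \frac{w_e\ell_e^2}{2q^6K^2R_e^2}\ \ge\ \frac1{2q^6K^4}.
\end{equation}

\emph{Scalings.} Write the motion as $(1+\xi)(y,t)$ for $0\le\xi\le1/K$, and let $D,s,\Theta$ denote the values at $\xi=0$. Then
\[
\frac{d\Psi}{d\xi}=D+\frac m{1+\xi}+\sum_{e\text{ active}}h_e(\xi)\,(s_e-a_e).
\]
Lemma~\ref{lem:inv} gives $|h_e(\xi)-\tilde h_e|\le12q^4w_e/(K\ell_e)$ and $\tilde h_e|s_e-\tilde s_e|\le w_e/K$. So the derivative is at least $\Theta-O(q^4W/K)$, which is positive if $W\le2m$.

\emph{Edge operations.} \textsc{Double} changes $P_e$ to $-2w_e\max\{x_e,1\}$, in terms of the old values, and so raises $\Psi$ by at least $\frac12q^4w_e(1-x_e)_+^2$. In a refresh, this is at least $q^2/32$ times the added weight. \textsc{Lift} directly follows a \textsc{Double}, so it multiplies a negative $P_e$ by $\tau$ and raises $\Psi$. \textsc{Stretch} lowers $\Psi$ by $w_ex_e/2\le1.5w_e$. Lengths start at $R_0$ and never exceed $R_L$, and all their decreases together amount to a factor of at most two. So each edge is stretched at most $q/5$ times.

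Consider any time up to the end of the first refresh, boost or carve that makes $W>2m$, if there is one. Then $W\le4\tau m\le M$, and all the estimates above apply. Only stretches lower $\Psi$, by at most $0.3qW$ in total. So the sum $I$ of all increases of $\Psi$ satisfies
\begin{equation}\label{eq:gain}
0\le I\le D+qW\le m+qW.
\end{equation}
Refreshes have thus added weight at most $32I/q^2=O(W/q)$. With Lemma~\ref{lem:hier}(2), this gives $W\le m+O(W/q)$, and so $W\le2m$. Hence $W$ never exceeds $2m$. The other two statements follow from \eqref{eq:alarm} and \eqref{eq:gain}.
\end{proof}

\begin{corollary}\label{cor:time}
A run takes total time $\Ot(m)$. In particular, every call of \textsc{Fix} returns or aborts.
\end{corollary}
\begin{proof}
Since $t$ grows from $M^{-2}$ to at most $M$, there are at most $qK$ scalings. Every shift ends with an alarm or an abort. Each refresh is caused by the start of the run, an alarm, a scaling, a weight increase or a carve, so there are $\Ot(m)$ refreshes. Lemma~\ref{lem:hier} bounds the time for the hierarchy.

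We store $y_v$ as the sum of offsets kept at the $L+1$ nodes containing $v$. A carved set copies the offset of its old node. Each node records the total distance it has been shifted and keeps its alarms in a heap. We also keep lists of the dirty edges and of the nodes that need attention. A refresh or shift then takes $q^{O(1)}$ operations, and a scaling takes $mq^{O(1)}$. All stored numbers are dyadic rationals with $q^{O(1)}$ bits, since each scaling adds only $\lg K$ bits of precision.
\end{proof}

\begin{lemma}\label{lem:cert}
When \textsc{Fix} returns, there is a feasible flow of cost less than $F+\frac12$ that is positive exactly on the active edges.
\end{lemma}
\begin{proof}
We add to $\tilde h$ a correction $g$ on the active edges with $|g_e|\le500w_e/(qR_e)$. We choose $g$ one level at a time, from the top down.

No active edge enters or leaves a node $X\in\cP_L$. So $b(X)=d(X)$ is an integer of absolute value at most $8m/(KR_L)<1$, and must be zero.

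Suppose that the corrections above level $i$ make the total unmet demand of every $X\in\cP_{i+1}$ zero. The unmet demands $\beta(Y)$ of the children of $X$ then sum to zero, and
\[
|\beta(Y)|\le\frac{2\vol(Y)}{KR_i}+\frac{500\vol(Y)}{qR_{i+1}}\le\frac{3\vol(Y)}{KR_i}.
\]
Give each active level-$i$ edge capacity $500w_e/(qR_i)$ in both directions. Let $A$ be a set of children with $\vol(A)\le\frac12\vol(X)$. By \eqref{eq:exp} and $\alpha/q=1/K$, the capacity of $\partial A$ is at least
\begin{equation}\label{eq:cut}
\frac{6\vol(A)}{KR_i}\ \ge\ 2\sum_{Y\subseteq A}|\beta(Y)|.
\end{equation}
By the max-flow min-cut theorem, $\beta$ can be routed among the children within these capacities. This defines $g$ on level $i$ and makes the unmet demand of every node of $\cP_i$ zero.

After level $0$, the vector $f=\tilde h+g$ meets all demands. It is positive on every active edge, because $\tilde h_e\ge w_e/\ell_e\ge w_e/R_e>|g_e|$. By \eqref{eq:dual} and Lemma~\ref{lem:inv},
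\begin{align*}
t\,(c^\top f-F-\tfrac12)&=\Theta-m+\sum_e\tilde h_e(s_e-\tilde s_e)+\sum_eg_e(s_e-a_e)\\
&\le-\frac m2+\frac WK+\frac{5500W}q<0.\qedhere
\end{align*}
\end{proof}

\section{Putting it all together}\label{sec:together}

By integrality and Lemma~\ref{lem:cert}, whenever \textsc{Fix} returns, a feasible flow of cost at most $F$ exists and every active edge is usable. It remains to show that a run is unlikely to abort, or to retire a usable edge, while such a flow exists.

Fix the sequence of deletions, and let $G_k$ be the graph after $k$ of them. Call $G_k$ \emph{good} if it has a feasible flow of cost at most $F$. For each good $G_k$ we fix a feasible flow $f^k$ of cost at most $F+\frac14$ that is at least $1/(8m^2U^2)$ on every usable edge. To obtain it, choose for each usable edge an integral feasible flow that uses it. Take the average of these flows with coefficient $1/(8mU^2)$, and a minimum-cost flow with the remaining coefficient. If no edge is usable, take $f^k=0$. These flows do not depend on the random bits.

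\begin{lemma}\label{lem:toll}
Let $G_k$ be good, and consider a run started on $G_k$ or an earlier graph. Stop it as soon as it aborts, retires an edge used by $f^k$, or returns from \textsc{Fix} on $G_k$. It stops for the first reason with probability at most $\frac14$, and for the second with probability at most $M^{-1/2}$.
\end{lemma}
\begin{proof}
Write $f=f^k$, and let $a,s,D,t$ be the values at the stopping time, treating a carve as a single step. Lemma~\ref{lem:inv} applies until then to all edges used by $f$. In particular, their slacks are positive and their tolls are bounded. By \eqref{eq:dual},
\begin{equation}\label{eq:weak}
s^\top f+D+t/4\le a^\top f.
\end{equation}

The initial tolls contribute at most $2R_0mU\le\frac14$ to $a^\top f$. By Lemma~\ref{lem:hier}(3), a carve whose zone contains $e$ raises its toll, in conditional expectation, by at most $2\tau/\rho$ times its slack at that time. By Lemma~\ref{lem:inv}(b,c), that slack is at most $12s_e$. An edge lies in at most $q$ zones, since each doubles its weight. We sum over the carves, and then use \eqref{eq:weak} and $D\ge-2qm$:
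\[
\E[a^\top f]\le\frac14+\frac{24\tau q}\rho\,\E[s^\top f]\le\frac14+\frac{24}{q^2}\bigl(\E[a^\top f]+2qm\bigr).
\]
Hence $\E[a^\top f]\le m/4$ and $\E[s^\top f]\le3qm$.

If the run aborts, then $D=m$ or $t=M$. In either case \eqref{eq:weak} gives $a^\top f\ge m$. By Markov's inequality, this has probability at most $\frac14$.

If it retires an edge $e$ used by $f$, then $w_e\ell_e^2\ge R_{L-1}^2\ge M^2$. So $s_e\ge M/(2\sqrt{2m})$, and $s^\top f\ge M/(16\sqrt{2m}\,m^2U^2)$. By Markov's inequality, this has probability at most $M^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Whenever a run aborts, we start a new one on the current graph with fresh random bits. After $q$ aborts in total we stop, and \textsc{Feasible} answers no from then on. Until then it answers yes, and \textsc{Usable} reports whether the edge is active. By Corollary~\ref{cor:time}, the total time is $\Ot(m)$.

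On a graph that is not good, \textsc{Fix} cannot return, so all remaining runs abort and the answer is correct. An error on a good graph requires one of two events.

The first is that some run retires an edge that is usable in the current good graph. Take the first such retirement in that run, and let $G_k$ be the graph at that time. Edges retired earlier were not usable then, and so are not used by $f^k$. By Lemma~\ref{lem:toll} and a union bound over $k$ and the runs, this event has probability at most $q(m+1)M^{-1/2}$.

The second is that all $q$ runs abort on good graphs. Apply Lemma~\ref{lem:toll} to the last good graph. Given the earlier runs, each run aborts on a good graph with probability at most $\frac14+M^{-1/2}\le\frac12$. So this event has probability at most $2^{-q}$.

Including the failure probability from Section~\ref{sec:hier}, the total is below $(mU)^{-\gamma}$ when $C$ is large. Correct answers are determined by the instance. Until the first error, an adaptive adversary therefore makes the same updates that it would make against an error-free data structure. That sequence is independent of our random bits, so the bound holds for it too. Appendix~\ref{app:updates} treats the other two kinds of update.
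\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
The maximum flow value only decreases, and the minimum cost only increases. Both are integers of size $(mU)^{O(1)}$. We pass through $O(\epsilon^{-1}\log(mU))$ integer thresholds, where consecutive ones differ by one or by a factor of at most $1+\epsilon$. Each time \textsc{Feasible} answers no, we restart with the next threshold. For maximum flow the threshold is the amount demanded between the two terminals, and for minimum cost it is $F$.

For item 2, direct the edges from left to right. Use unit capacities, zero costs, $F=0$, and demands $-1$ on the left and $1$ on the right.

For item 3, use unit capacities, zero costs and demands, and $F=0$. The SCCs are the connected components of the usable edges, taken as undirected. These components can be maintained in time $\Ot(m)$ \cite{HLT01}.
\end{proof}

\section{Conclusion}

The near-linear bound for decremental SCCs extends to arbitrary demands, capacities and costs. We leave three questions open.
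\begin{itemize}
\item Is there a \emph{deterministic} near-linear decremental algorithm, even for SCCs? Ours needs randomness both for expander decomposition and to keep the tolls of an unknown flow small.
\item Can the number of logarithmic factors be brought close to the four of \cite{BPW19}?
\item Can a witness flow be queried edge by edge in polylogarithmic time? Appendix~\ref{app:flow} only produces a whole flow in time $\Ot(m)$.
\end{itemize}

\appendix

\section{Cost increases and capacity decreases}\label{app:updates}

We assume that all input data remain integers bounded by $U$. There are then $O(mU)$ updates, which the union bound of Section~\ref{sec:together} can absorb. Each update below is followed by a call of \textsc{Fix}.

\paragraph{Cost increases.}
If the edge is active, we set its new cost, call \textsc{Stretch} while it remains active and $x_e\ge2$, and mark it dirty. For the analysis, let the cost rise continuously, with a stretch whenever $x_e\ge2$. Lemma~\ref{lem:inv} continues to hold. A rising slack lowers $P_e$, and the bound on the number of stretches is unchanged, so Lemma~\ref{lem:energy} holds too. Lemma~\ref{lem:toll} holds because $f^k$ costs at most $F+\frac14$ under all earlier costs as well.

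\paragraph{Capacity decreases.}
Suppose that the capacity of the input edge $e=(u,v)$ drops by $\Delta$, and let $e'=(v,v_e)$ be its edge of cost zero. The update moves $\Delta$ units of demand from $v_e$ to $v$, and we adjust the stored sums. A feasible flow of the new instance becomes one of the old instance when $\Delta$ is added on $e'$. So no edge becomes usable, and a good instance has only good predecessors.

The update changes $D$ by $\Delta(y_v-y_{v_e})=\Delta(s_{e'}-a_{e'})$. Let $\hat D$ be $D$ minus the sum of these jumps in the current run. We use $\hat D$ in place of $D$ in the abort test and in $\Psi$, but not in $\Theta$. Shifts and scalings change $D$ and $\hat D$ equally. So Lemma~\ref{lem:energy} holds with $\hat D$ in its statement, and Lemma~\ref{lem:cert} is unaffected.

In Lemma~\ref{lem:toll}, we extend $f^k$ as follows. For each capacity decrease between the start of the run and update $k$, put its amount $\Delta$ on a private copy of its edge $e'$. The copy shares the slack, length and toll of $e'$ until that decrease, and these values are frozen afterwards. We regard $e'$ as used by $f^k$ while it has an unfrozen copy, and it then carries at least one unit.

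At every moment, $f^k$ together with the unfrozen copies is feasible for the current instance and so satisfies \eqref{eq:dual}. The frozen copies contribute exactly $D-\hat D$ to $(s-a)^\top f$. Hence \eqref{eq:weak} holds for the extended vector, with $\hat D$ in place of $D$. The bound on expected tolls applies to each copy up to the time it is frozen. The rest of Section~\ref{sec:together} is unchanged.

\section{Computing a flow}\label{app:flow}

\begin{theorem}
If an instance is feasible, an integral minimum-cost flow can be computed in time $\Ot(m)$ with high probability.
\end{theorem}
\begin{proof}
Find the minimum cost $F$ by binary search with Theorem~\ref{thm:main}, and take a run for this $F$ in which \textsc{Fix} returns. We solve each routing problem in the proof of Lemma~\ref{lem:cert} by Dinitz's blocking flow algorithm.

Let $A$ be a set of children with $\vol(A)\le\frac12\vol(X)$. By \eqref{eq:cut}, the net flow of any partial routing across $\partial A$ is at most half of the capacity of $\partial A$. An edge has residual capacity at most twice its capacity. So in each direction, the edges of $\partial A$ with positive residual capacity have weight at least $w(\partial A)/4\ge\alpha\vol(A)/288$. Residual out-balls and in-balls thus exceed half the volume of $X$ within $O(q/\alpha)$ hops.

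It follows that $O(q/\alpha)$ blocking flows suffice, and each takes time $\Ot(\vol(X))$ \cite{ST83}. Summing over all nodes, we obtain a feasible flow of cost less than $F+\frac12$ in time $\Ot(m)$. With integer demands, a fractional flow can be rounded to an integral one of no greater cost in $O(m\log m)$ operations \cite{KP15}.
\end{proof}

\end{document}
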